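\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newtheorem{cl}{Claim}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\T{{\cal T}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dm}{dem}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\poly}{poly}

\title{Sparsest Cut within a Polylogarithm of the Treewidth in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The input to the sparsest cut problem is (i) an undirected graph $G$ with edge capacities and (ii) an arbitrary demand for each pair of vertices. We seek a cut that minimizes the ratio of its capacity to the demand it separates. We give a randomized $O(\log^{3/2}k)$-approximation algorithm, where $k$ is the treewidth of $G$. Its running time is a fixed polynomial in the input size, whatever the value of $k$. Earlier results give only $O(\sqrt{k\log k})$ in polynomial time, and whether a polylogarithmic ratio is possible was asked by Chalermsook, Kaul, Mnich, Spoerhase, Uniyal and Vaz.

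\smallskip
The algorithm rounds a Sherali-Adams relaxation with semidefinite constraints. Its main ingredient is a way to add up random Lipschitz functions at many well-separated distance scales while stretching each edge by only a constant factor in expectation. This takes one conditioning step per scale.
\end{abstract}

\section{Introduction}

Sparsest cut is a basic graph-partitioning problem and a standard subroutine in divide-and-conquer algorithms. On $n$-vertex graphs with general demands, the best known approximation ratio is $O(\sqrt{\log n})$~\cite{CNR}, and every constant ratio has recently been shown to be NP-hard~\cite{OAhard}.

Much better ratios are available when the graph has small treewidth $k$. There is a $2$-approximation in time $n^{O(k)}$~\cite{GTW}, and an $O(k^2)$-approximation in time $2^{O(k)}\poly(n)$~\cite{CKM}. These algorithms have a variable for every way of cutting a bag of the tree-decomposition, so they stop being polynomial once $k$ is much larger than $\log n$. For a graph of treewidth $\log^2 n$, for example, they give nothing in polynomial time. Chalermsook et al.~\cite[\S1.3]{CKM} asked whether a ratio of $\log^{O(1)}k$ can be achieved in polynomial time for all $k$. The case of uniform demands was later settled by Filtser et al.~\cite{FFI}. That case involves a single distance scale, whereas general demands can be spread over $\log n$ scales.

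In this paper, we answer the question affirmatively for general demands.

\paragraph{Problem definition.} An instance consists of (i) an $n$-vertex graph $G=(V,E)$ with capacities $\cp:E\to\mathbb{Z}_{>0}$, and (ii) demands $\dm:\binom V2\to\mathbb{Z}_{\ge0}$, not all zero. Write $\delta S$ for the set of pairs with exactly one vertex in $S$. The problem is to find
\begin{equation}
\Phi^*\;=\;\min_{S\subseteq V:\ \dm(\delta S)>0}\Phi(S),\qquad\mbox{where }\ \Phi(S)=\frac{\cp(\delta S)}{\dm(\delta S)}.
\end{equation}
Treewidth always refers to $G$. The demands are unrestricted.

\subsection{Our Results and Techniques}

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given any sparsest cut instance, returns with probability at least $\frac12$ a set $S$ with
$$\Phi(S)\;\le\;O\big(\log^{3/2}(k+1)\big)\cdot\Phi^*,$$
where $k$ is the treewidth of $G$. The polynomial bounding the running time does not depend on $k$, and no tree-decomposition needs to be supplied.
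\end{theorem}

Earlier work gives the ratio $O(\sqrt{k\log k})$ in polynomial time: use the $k^{O(k)}\poly(n)$-time algorithm of~\cite{CKM} when $k\log k\le\log n$, and the algorithm for general graphs otherwise. Theorem~\ref{thm:main} improves this exponentially. It also improves on $O(\sqrt{\log n})$ whenever $\log k=o(\log^{1/3}n)$. In particular:

\begin{corollary}
Sparsest cut on graphs of treewidth $\log^{O(1)}n$ has a randomized polynomial-time $O((\log\log n)^{3/2})$-approximation algorithm.
\end{corollary}

We do not know whether the exponent $3/2$ is optimal. An exponent below $1/2$ would improve the ratio for general graphs.

\smallskip
A solution of our relaxation gives a distance $d(u,v)$, the ``probability'' that $u$ and $v$ are separated. We want a random function $F:V\to\R$ for which $\E|F(u)-F(v)|$ is $O(d(u,v))$ on edges and not much less than $d(u,v)$ on all pairs. For the pairs at one distance scale, a random Lipschitz function does this. Adding such functions over all scales, however, makes the stretch of an edge grow with the number of scales.

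We avoid this growth by an identity for $\{0,1\}$ random variables $x_u,x_c$:
\begin{equation}\label{eq:intro}
\begin{aligned}
\Pr[x_u=1]+\Pr[x_u\ne x_c]&\;=\;2\Pr[x_u=1,\,x_c=0]+\Pr[x_c=1],\\
\Pr[x_u=1]-\Pr[x_u\ne x_c]&\;=\;2\Pr[x_u=1,\,x_c=1]-\Pr[x_c=1].
\end{aligned}
\end{equation}
Start with the marginals $F(u)=\Pr[x_u=1]$ and add, with a random sign, the distance from $u$ to a \emph{landmark} vertex $c$. By~\eqref{eq:intro}, up to an additive constant, the result is again a vector of marginals. It belongs to the solution restricted to a random value of $x_c$ and scaled by two. In expectation this solution has the same distances as before, so the step can be repeated at no cost. We approximate each single-scale function by one that is \emph{piecewise} the distance to a landmark plus a constant. We apply~\eqref{eq:intro} in each piece, and then continue inside the pieces at a much smaller scale.

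Small treewidth lets us choose the landmarks of a vertex among $t=\poly(k,\log n)$ ancestors that are fixed in advance. Our scales are a factor $\poly(t)$ apart, so each vertex uses $O(\log n/\log t)$ landmarks. A relaxation that provides for every such choice therefore has polynomial size. We lose $O(\log t)$ by skipping scales and $O(\sqrt{\log t})$ within a scale. Finally, $\log t=O(\log k)$ unless $k$ is so small that a known exponential-time algorithm runs in polynomial time.

\subsection{Related Work}

For general graphs, the $O(\log n)$ ratio of~\cite{AR,LLR} was improved to $O(\sqrt{\log n})$ for uniform demands by Arora, Rao and Vazirani~\cite{ARV}. For general demands, Arora, Lee and Naor~\cite{ALN} obtained $O(\sqrt{\log n}\log\log n)$, and Chang, Naor and Ren~\cite{CNR} removed the last factor.

Chlamt\'a\v{c}, Krauthgamer and Raghavendra~\cite{ChKR} were the first to apply the Sherali-Adams hierarchy~\cite{SA} to sparsest cut on graphs of bounded treewidth. Gupta, Talwar and Witmer~\cite{GTW} obtained the ratio $2$, and Cohen-Addad, M\"omke and Verdugo~\cite{CMV} matched it in time $2^{2^{O(k)}}\poly(n)$. The closest results to ours are the trade-offs of~\cite{CKM}. They include the ratio $O(\log^2k)$ in time $k^{O(k)}\poly(n)$, and Theorem~\ref{thm:ckm} below, which we use for very small $k$.

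The metric LP has gap $O(\sqrt{\log k\log n})$ on graphs of treewidth $k$~\cite{FFI}. The dependence on $n$ there comes from combining scales by measured descent~\cite{KLMN}. A recent preprint~\cite{OAtw} bounds this gap by a function of $k$ alone, but gives no explicit estimate of the function. Its proof also adds Lipschitz perturbations of opposite signs. It controls their accumulation in a different way, with a list of functions whose length exceeds $k!$.

We borrow three techniques. Indexing Sherali-Adams variables by root-leaf paths of a shallow decomposition, and rounding by successive conditioning, is the approach of~\cite{GTW}, and of Lee, Nagarajan and Shen~\cite{LNS} for constrained max-cut. Those algorithms condition on entire bags, while we condition on a few vertices chosen from the solution itself. The proof in \S\ref{sec:gauss} adapts the chaining argument of~\cite{ARV}, in the form that studies Gaussian maxima over growing balls~\cite{Rot,CNR}. The randomly shifted distances in \S\ref{sec:landmark} are a standard way to partition a metric~\cite{CaKR,MPX}.

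\section{Preliminaries}\label{sec:prelim}

\noindent\emph{Basic definitions.} We write $\log$ for the logarithm to base two. A \emph{metric} may assign distance zero to distinct points. A metric $d$ has \emph{negative type} if there are vectors $z_u$ with $d(u,v)=\|z_u-z_v\|_2^2$. As usual, we describe the rounding with exact real arithmetic and continuous random variables; polynomially many bits of precision suffice.

\paragraph{Elimination trees.} Let $\T$ be a rooted tree on vertex set $V$. Let $A(u)$ be the set of ancestors of $u$, including $u$. Two vertices are \emph{comparable} if one is an ancestor of the other, and a \emph{chain} is a set of pairwise comparable vertices. The \emph{height} of $\T$ is $\max_u|A(u)|$. We call $\T$ an \emph{elimination tree} of $G$ if the two ends of every edge of $G$ are comparable.

We need only the following two facts about treewidth.

\begin{theorem}[\cite{FLSPW,BGHK}]\label{thm:tree}
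Given a graph of treewidth $k\ge1$, one can compute in polynomial time an integer $k'$ with $k\le k'=O(k^2)$, and an elimination tree of height at most $(k'+1)(1+\log n)$.
\end{theorem}

Here $k'$ is the width of the tree-decomposition found by~\cite[Theorem 1.1]{FLSPW}. The elimination tree is built in the standard way~\cite{BGHK}: choose a bag whose removal leaves components of at most half the size, list its vertices as a path, and recurse on the components below it.

\begin{theorem}[{\cite[Theorem 1.1]{CKM}}]\label{thm:ckm}
Sparsest cut on graphs of treewidth $k$ has an $O(1)$-approximation algorithm whose running time is $2^{O(k^2)}$ times a polynomial in the input size.
\end{theorem}

\paragraph{Landmark functions.} Fix $\T$, a set $C\subseteq V$ and a metric $d$ on $C$. A function $f:C\to\R$ is \emph{Lipschitz along $\T$} if $|f(a)-f(b)|\le d(a,b)$ for all comparable $a,b\in C$.

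\begin{definition}\label{def:landmark}
A \emph{landmark function} on $(C,d)$ is a function $g:C\to\R$ that is Lipschitz along $\T$, together with a landmark $\ell(u)\in A(u)\cap C$ for each $u\in C$, such that $g(u)-d(u,\ell(u))$ depends only on $\ell(u)$.
\end{definition}

The next theorem handles one distance scale. It is proved in Section~\ref{sec:single}.

\begin{theorem}[Single scale]\label{thm:single}
For $t\ge2$ there is $\beta=\beta(t)$, with $1\le\beta=O(\sqrt{\log t})$, such that the following holds. Let $\T$ have height at most $t$, let $d$ be a metric of negative type on $C\subseteq V$, and let $0<\epsilon\le r/(2t\beta)$. In polynomial time one can sample a landmark function $(g,\ell)$ on $(C,d)$ such that:
\begin{enumerate}
\item \emph{(range)} $|g(u)|\le2r$ for all $u\in C$;
\item \emph{(stability)} $\Pr[\ell(a)\ne\ell(b)]\le2t\,d(a,b)/\epsilon$ for all comparable $a,b\in C$;
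\item \emph{(separation)} $\E|g(u)-g(v)|\ge r/(2\beta)$ for all $u,v\in C$ with $r\le d(u,v)\le2r$.
\end{enumerate}
\end{theorem}

\section{Approximation Algorithm for Shallow Elimination Trees}\label{sec:alg}

This section establishes the following theorem.

\begin{theorem}\label{thm:depth}
Given a sparsest cut instance and an elimination tree of height at most $t$, where $t\ge\max\{2,\log n\}$, one can find an $O(\log^{3/2}t)$-approximate solution in polynomial time with probability at least $\frac12$.
\end{theorem}

\paragraph{Algorithm outline:} We solve a relaxation that can be conditioned on any short chain of $\T$. We round its solution to a function $F:V\to\R$, working from large scales to small ones. The output is the best threshold cut of $F$.

\smallskip
Let $t_0\ge16$ be a constant such that $t\ge2\beta(t)$ for all $t\ge t_0$. We may take $t$ to be the maximum of $t_0$, $\lceil\log n\rceil$ and the height of $\T$, so that $t=O(n)$. Let $\Lambda$ be the power of two with $t^2\le\Lambda<2t^2$, and set
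$$L=2+\lceil\log_\Lambda(4n^2)\rceil,\qquad R_j=\Lambda^{3-j},\qquad\kappa=32\beta(1+\log\Lambda).$$
Then $\kappa=O(\log^{3/2}t)$. Since $\log\Lambda\ge8$ and $\log n\le t$, we also have
\begin{equation}\label{eq:params}
3\le L\le t,\qquad R_{L+1}\le\frac1{4n^2},\qquad\Lambda^L\le4n^2\Lambda^3.
\end{equation}

\subsection{Semidefinite Program}

The case $\Phi^*=0$ is solved by computing connected components, so assume $\Phi^*>0$. Fix an optimal set $S^*$. We guess the largest demand $\Delta$ of a pair in $\delta S^*$, and a power of two $\lambda$ with $2\Phi^*\le\lambda\le4\Phi^*$. There are polynomially many guesses. The algorithm tries all of them and keeps the best cut, and we analyze a correct one. Let $\dm'$ be obtained from $\dm$ by setting all demands larger than $\Delta$ to zero.

We use the following notation.
\begin{itemize}
\item An \emph{assignment} $\alpha$ is a conjunction of literals $x_v=0$ or $x_v=1$, where $x_v$ indicates whether $v\in S$. The set of vertices that it mentions is $\dom\alpha$.
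\item $\alpha$ is \emph{short} if $\dom\alpha$ is a chain of at most $L$ vertices.
\item ${\cal P}$ is the family of sets $J\cup K$, where $J$ is a chain with $|J|\le L$, and $K\subseteq V$ is any set with $|K|\le3$.
\end{itemize}
There is a variable $y(\alpha)$ for each assignment with $\dom\alpha\in{\cal P}$. Repeated literals are ignored, and $y(\alpha)=0$ if $\alpha$ is contradictory. For short $\alpha$, define
\begin{align*}
m_\alpha(u)&=y(\alpha\wedge x_u=1),\\
M_\alpha(u,v)&=y(\alpha\wedge x_u=1\wedge x_v=1),\\
d_\alpha(u,v)&=y(\alpha\wedge x_u=1\wedge x_v=0)+y(\alpha\wedge x_u=0\wedge x_v=1).
\end{align*}
In this section, $m$ and $d$ without a subscript refer to the empty assignment. The relaxation is:
\begin{align}
&\mbox{maximize }\ \lambda\sum_{\{u,v\}}\dm'(u,v)\,d(u,v)-\sum_{\{a,b\}\in E}\cp(a,b)\,d(a,b)\tag{SDP}\label{SDP}\\
&y(\alpha)=y(\alpha\wedge x_v=0)+y(\alpha\wedge x_v=1)\qquad\forall\alpha,v:\ \dom\alpha\cup\{v\}\in{\cal P};\label{c:sa}\\
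&y(\emptyset)=1,\qquad y(\alpha)\ge0\qquad\forall\alpha:\ \dom\alpha\in{\cal P};\label{c:pos}\\
&M_\alpha\succeq0\qquad\forall\mbox{ short }\alpha.\label{c:psd}
\end{align}

\begin{cl}\label{cl:local}
Let $y$ be feasible and $\alpha$ short. Then $d_\alpha$ is a metric of negative type, and $|m_\alpha(u)-m_\alpha(v)|\le d_\alpha(u,v)$. If the assignments $\alpha_\xi=(\alpha\wedge x_c=\xi)$, $\xi\in\{0,1\}$, are also short, then for all $u,v\in V$,
\begin{align}
d_\alpha(u,v)&=d_{\alpha_0}(u,v)+d_{\alpha_1}(u,v),\label{eq:split}\\
m_\alpha(u)+(-1)^\xi d_\alpha(u,c)&=2m_{\alpha_\xi}(u)+(-1)^\xi m_\alpha(c).\label{eq:key}
\end{align}
\end{cl}
\begin{proof}
By~\eqref{c:sa} and~\eqref{c:pos}, for any three vertices $y(\alpha\wedge\cdot)$ is a nonnegative measure on their labelings, and these measures are consistent. This gives the triangle inequality, the bound on $|m_\alpha(u)-m_\alpha(v)|$, and~\eqref{eq:split}. Also $d_\alpha(u,v)=M_\alpha(u,u)+M_\alpha(v,v)-2M_\alpha(u,v)$, so $d_\alpha$ has negative type by~\eqref{c:psd}. For~\eqref{eq:key}, let $q_{ij}=y(\alpha\wedge x_u=i\wedge x_c=j)$ and substitute
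$$m_\alpha(u)=q_{10}+q_{11},\quad d_\alpha(u,c)=q_{10}+q_{01},\quad m_\alpha(c)=q_{01}+q_{11},\quad m_{\alpha_\xi}(u)=q_{1\xi}.$$
Both sides equal $2q_{10}+q_{01}+q_{11}$ for $\xi=0$, and $q_{11}-q_{01}$ for $\xi=1$. \qed
\end{proof}

\subsection{The Rounding Algorithm}

The algorithm maintains a function $F:V\to\R$ and a partition of $V$ into \emph{clusters}. Each cluster $C$ carries an assignment $\alpha_C$ and a weight $\omega_C$, and we write
$$m_C=\omega_C\,m_{\alpha_C},\qquad d_C=\omega_C\,d_{\alpha_C}.$$
Initially $F=m$, and $V$ is the only cluster, with the empty assignment and weight one. Each random choice below uses fresh randomness.

\medskip\noindent\textbf{Algorithm 1.} For rounds $j=1,\dots,L$:
\begin{enumerate}
\item Toss a fair coin $\chi_j\in\{0,1\}$. The round is \emph{active} if $(\chi_{j-2},\chi_{j-1},\chi_j)=(0,0,1)$, where $\chi_{-1}=\chi_0=0$. If it is not active, go to the next round.
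\item Choose $r$ uniformly among the $1+\log\Lambda$ powers of two in $[R_{j+1},R_j]$.
\item For each cluster $C$ present at the start of the round:
\begin{enumerate}
\item Sample $(g,\ell)$ on $(C,d_C)$ by Theorem~\ref{thm:single}, with this $r$ and $\epsilon=R_{j+2}$.
\item Choose a fair bit $\xi$, and add $(-1)^\xi g(u)$ to $F(u)$ for every $u\in C$.
\item Replace $C$ by the nonempty sets $\ell^{-1}(c)$. The new cluster $\ell^{-1}(c)$ gets the assignment $\alpha_C\wedge x_c=\xi$ and the weight $2\omega_C$.
\end{enumerate}
\item For each new cluster, choose an \emph{offset} uniformly from $\{-R_{j+3},R_{j+3}\}$ and add it to $F$ on that cluster.
\end{enumerate}
Return the sparsest of the threshold sets $\{u:F(u)>\theta\}$, $\theta\in\R$.

\medskip
Step 3(a) is legitimate because $\epsilon\le r/\Lambda\le r/t^2\le r/(2t\beta)$. Note that $\xi$ is a fair bit and is not drawn from the marginal of $x_c$. We never divide by $y(\alpha_C)$, so it does no harm if this value is zero. Note also that any two active rounds are at least three apart.

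\subsection{Algorithm Analysis}

\begin{lemma}\label{lem:sdp}
In polynomial time one can find a feasible solution of~\eqref{SDP} for which $Q:=\sum\dm'(u,v)\,d(u,v)$ satisfies $Q\ge\Delta/4$ and $\sum\cp(a,b)\,d(a,b)\le\lambda Q$.
\end{lemma}
\begin{proof}
Every chain lies in some set $A(u)$. Hence there are at most $n(2t+1)^L\le n\Lambda^L$ non-contradictory short assignments, and at most $(2n+1)^3$ times as many variables. This is polynomial by~\eqref{eq:params}.

Setting $y(\alpha)=1$ if $S^*$ satisfies $\alpha$, and $y(\alpha)=0$ otherwise, gives a feasible solution. Its value is $(\lambda-\Phi^*)\dm(\delta S^*)\ge\lambda\Delta/2$. Any feasible solution of value at least $\lambda\Delta/4$ has both stated properties, so we may allow an additive error of $\lambda\Delta/4$.

The ellipsoid method finds an exactly feasible rational point with this error, provided that the bounded feasible region contains a known ball of radius $2^{-\poly(n)}$ within the affine space defined by the equalities~\cite{GLS}. On that space, the row of $M_\alpha$ indexed by $u\in\dom\alpha$ is zero if $\alpha$ sets $x_u=0$, and all rows for which $\alpha$ sets $x_u=1$ coincide. Delete the zero and duplicate rows and columns. At the point $y(\alpha)=2^{-|\dom\alpha|}$ all variables are positive. Each reduced matrix there is a Gram matrix of linearly independent functions on a Boolean cube, so it is positive definite. All entries have polynomial bit-length, which gives the required ball. \qed
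\end{proof}

We now fix this solution and analyze Algorithm 1. \emph{Time $j$} means the start of round $j$, and time $L+1$ is the end of the last round. Let $F_j$ be the function $F$ at time $j$. By the range property, round $j$ changes each value of $F$ by at most
\begin{equation}\label{eq:amp}
2R_j+R_{j+3}\;\le\;3R_j.
\end{equation}

\begin{cl}\label{cl:inv}
At every time and for every cluster $C$, the assignment $\alpha_C$ is short and $F-m_C$ is constant on $C$.
\end{cl}
\begin{proof}
Each round adds at most one literal to $\alpha_C$, and its vertex is an ancestor of every vertex of $C$. So $\alpha_C$ is short.

The second statement holds at time 1. Suppose that it holds for $C$ at the start of an active round, and let $C'=\ell^{-1}(c)$ be a new cluster inside $C$. By Definition~\ref{def:landmark}, $g-d_C(\cdot,c)$ is constant on $C'$. The offset is also constant on $C'$. After the round, $F$ therefore agrees on $C'$ with $m_C+(-1)^\xi d_C(\cdot,c)$ up to a constant. By~\eqref{eq:key} multiplied by $\omega_C$, this is $m_{C'}$ plus a constant. \qed
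\end{proof}

Fix two vertices $u,v$. They are \emph{together} at time $j$ if they lie in the same cluster $C$, and then we set $D_j=d_C(u,v)$. Otherwise we set $D_j=D_{j-1}$. They are \emph{split in round $j$} if they are together at time $j$ but not at time $j+1$. Finally, let $\Gamma_j=F_j(u)-F_j(v)$.

\begin{cl}\label{cl:mart}
Both $(D_j)$ and $(\Gamma_j)$ are martingales with respect to the history of the algorithm. Moreover, $D_1=d(u,v)\le1$ and $0\le D_{j+1}\le2D_j$.
\end{cl}
\begin{proof}
Condition on the history before round $j$, and on the coin, the scale and the landmark functions of round $j$. Only the bits $\xi$ and the offsets remain random, so the change in $F$ has mean zero.

We have $D_{j+1}=D_j$ unless the round is active, $u$ and $v$ lie in one cluster $C$, and they receive the same landmark $c$. In that case $D_{j+1}=2\omega_C\,d_{\alpha_C\wedge x_c=\xi}(u,v)$. By~\eqref{eq:split}, its two possible values are nonnegative and have average $D_j$. \qed
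\end{proof}

Lemma~\ref{lem:upper} bounds the stretch of comparable pairs, which include all edges of $G$. Lemma~\ref{lem:lower} bounds the contraction of arbitrary pairs.

\begin{lemma}\label{lem:upper}
If $u$ and $v$ are comparable, then $\E|\Gamma_{L+1}|\le30\,d(u,v)$.
\end{lemma}
\begin{proof}
If $u,v$ are together at time $j$ in cluster $C$, then Claims~\ref{cl:inv} and~\ref{cl:local} give
$$|\Gamma_j|=|m_C(u)-m_C(v)|\le D_j.$$
In particular, $|\Gamma_{L+1}|\le D_{L+1}$ if they are never split.

Suppose that they are split in round $j$, so that $D_{L+1}=D_j$. Step 3(b) of that round changes $F(u)-F(v)$ by at most $D_j$, because $g$ is Lipschitz along $\T$. The offsets change it by at most $2R_{j+3}$. Rounds $j+1$ and $j+2$ are not active. By~\eqref{eq:amp}, the later rounds change it by at most $6\sum_{i\ge j+3}R_i\le12R_{j+3}$. Thus in every case
$$|\Gamma_{L+1}|\;\le\;2D_{L+1}+14\sum_{j=1}^LR_{j+3}\cdot\mathbf 1[\mbox{$u,v$ are split in round $j$}].$$
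By Claim~\ref{cl:mart}, $\E D_j=d(u,v)$ for all $j$. By the stability property, a split in round $j$ has probability at most $2t\,\E[D_j]/R_{j+2}$. Hence
$$\E|\Gamma_{L+1}|\le\Big(2+\frac{28\,tL}{\Lambda}\Big)d(u,v)\le30\,d(u,v),$$
where we used $L\le t$ and $\Lambda\ge t^2$. \qed
\end{proof}

\begin{lemma}\label{lem:lower}
For all $u,v\in V$, we have $\kappa\cdot\E|\Gamma_{L+1}|\ge d(u,v)-\frac1{4n^2}$.
\end{lemma}
\begin{proof}
Let $\tau$ be the first time $j\le L-2$ at which either $u,v$ are not together or $D_j>R_{j+3}$. Let $\tau=L-2$ if there is no such time. This is a bounded stopping time, so $\E D_\tau=d(u,v)$. Write $\E[X;{\cal E}]$ for $\E[X\mathbf 1_{\cal E}]$. Since $(\Gamma_j)$ is a martingale, every event ${\cal E}$ that is determined by time $j$ satisfies
\begin{equation}\label{eq:sub}
\E[\,|\Gamma_{L+1}|\,;{\cal E}]\;\ge\;\E[\,|\Gamma_j|\,;{\cal E}].
\end{equation}
We distinguish three cases according to the state at time $\tau$.

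\smallskip\noindent\emph{Case 1: $u,v$ are not together.} Let ${\cal E}$ be the event that this case occurs and $\tau=j$. On ${\cal E}$, the pair was split in round $j-1$, and $D_j=D_{j-1}\le R_{j+2}$ by the minimality of $\tau$. The event ${\cal E}$ is determined before the offsets of round $j-1$ are drawn. The offsets of $u$ and $v$ are independent, so their difference takes each of the values $\pm2R_{j+2}$ with probability $\frac14$. Since $|x+z|+|x-z|\ge2|z|$ for all reals $x,z$, we get $\E[|\Gamma_j|;{\cal E}]\ge R_{j+2}\Pr[{\cal E}]$. With~\eqref{eq:sub} and $\kappa\ge1$, this gives
\begin{equation}\label{eq:case}
\kappa\cdot\E[\,|\Gamma_{L+1}|\,;{\cal E}]\;\ge\;\E[D_\tau;{\cal E}].
\end{equation}

\smallskip\noindent\emph{Case 2: $u,v$ are together and $D_\tau>R_{\tau+3}$.} Let ${\cal E}$ be the event that this case occurs and $\tau=j$. Condition on a history up to time $j$ that lies in ${\cal E}$. If $j=1$, then $D_1\le1=R_3$. If $j>1$, then $D_j\le2D_{j-1}\le2R_{j+2}$. Either way, $R_{j+3}<D_j\le2R_{j+2}$. So there is a power of two $r\in[R_{j+3},R_{j+2}]$ with $r\le D_j\le2r$.

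Note that $j+2\le L$. With probability $\frac1{8(1+\log\Lambda)}$, we have $(\chi_j,\chi_{j+1},\chi_{j+2})=(0,0,1)$ and round $j+2$ chooses this $r$. Condition on that as well. Rounds $j$ and $j+1$ do nothing, so round $j+2$ samples $g$ on a cluster $C\supseteq\{u,v\}$ with $d_C(u,v)=D_j$. Then
$$\Gamma_{j+3}=\Gamma_j+(-1)^\xi\big(g(u)-g(v)\big)+(\mbox{difference of the offsets}).$$
Average first over the offsets, using Jensen's inequality, and then over $\xi$. The conditional expectation of $|\Gamma_{j+3}|$ is at least $\E|g(u)-g(v)|$. By the separation property, this is at least $r/(2\beta)\ge D_j/(4\beta)$. Hence $\E[|\Gamma_{j+3}|;{\cal E}]\ge\E[D_j;{\cal E}]/\kappa$, and~\eqref{eq:sub} at time $j+3$ again gives~\eqref{eq:case}.

\smallskip\noindent\emph{Case 3: neither of the above.} Then $\tau=L-2$ and $D_\tau\le R_{L+1}\le\frac1{4n^2}$.

\smallskip
The events ${\cal E}$ in Cases 1 and 2, over all $j$, are disjoint. Summing~\eqref{eq:case} over them and adding Case 3 gives $d(u,v)=\E D_\tau\le\kappa\,\E|\Gamma_{L+1}|+\frac1{4n^2}$. \qed
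\end{proof}

\paragraph{Proof of Theorem~\ref{thm:depth}.} For the final function $F$, let
$$\cp(F)=\sum_{\{a,b\}\in E}\cp(a,b)|F(a)-F(b)|,$$
and define $\dm'(F)$ in the same way. Lemmas~\ref{lem:sdp} and~\ref{lem:upper} give $\E\cp(F)\le30\lambda Q$. The total of $\dm'$ is at most $n^2\Delta/2$, so Lemmas~\ref{lem:sdp} and~\ref{lem:lower} give $\E\dm'(F)\ge(Q-\Delta/8)/\kappa\ge Q/(2\kappa)$. Therefore
$$\Psi:=\dm'(F)-\frac{\cp(F)}{120\kappa\lambda}\qquad\mbox{satisfies}\qquad\E\Psi\ge\frac Q{4\kappa}\ge\frac\Delta{16\kappa}.$$
By~\eqref{eq:amp}, we always have $|F(u)|\le1+6\Lambda^2\le7\Lambda^2$, and hence $\Psi\le7n^2\Lambda^2\Delta$. It follows that $\Pr[\Psi>0]\ge1/(112\kappa n^2\Lambda^2)$. Among polynomially many independent runs, some run has $\Psi>0$ with probability at least $\frac12$.

Consider such a run, and let $S_\theta=\{u:F(u)>\theta\}$. We have $\cp(F)=\int\cp(\delta S_\theta)\,d\theta$, and likewise for $\dm'$. So some $\theta$ satisfies $\cp(\delta S_\theta)<120\kappa\lambda\dm'(\delta S_\theta)$. Since $\dm'\le\dm$ and $\lambda\le4\Phi^*$, this set has $\Phi(S_\theta)\le480\kappa\,\Phi^*$. \qed

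\section{Landmark Functions at a Single Scale}\label{sec:single}

Here we prove Theorem~\ref{thm:single}. Throughout, $\T$ has height at most $t$, $d$ is a metric of negative type on $C\subseteq V$, and $r>0$. We first construct a Lipschitz function with the separation property. We then approximate it by a landmark function.

\subsection{Separating Pairs}\label{sec:gauss}

\begin{lemma}\label{lem:gauss}
There is $\beta=\beta(t)$, with $1\le\beta=O(\sqrt{\log t})$, for which one can sample in polynomial time a function $f:C\to[-r,r]$ that is Lipschitz along $\T$ and satisfies $\E|f(u)-f(v)|\ge r/\beta$ whenever $r\le d(u,v)\le2r$.
\end{lemma}

Join every comparable pair $a,b\in C$ by an edge of length $d(a,b)$. Let $\rho$ be the shortest-path distance in this graph, which may be infinite. Then $\rho\ge d$, with equality on comparable pairs.

\begin{cl}\label{cl:anc}
If $\rho(u,w)<\infty$, then some $c\in A(u)\cap A(w)\cap C$ has $d(u,c)+d(c,w)\le\rho(u,w)$.
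\end{cl}
\begin{proof}
Let $c$ be a vertex of least depth on a shortest $u$--$w$ path. A vertex that is comparable with a descendant of $c$, and is at least as deep as $c$, is itself a descendant of $c$. So by induction outwards from $c$, the whole path lies in the subtree of $c$. Now apply the triangle inequality for $d$ to the two parts of the path. \qed
\end{proof}

Write $d(u,v)=\|z_u-z_v\|_2^2$. Let $\gamma$ be a standard Gaussian vector and $X_u=\langle\gamma,z_u\rangle$. Set
$$s=\frac r{2000},\qquad B=2\sqrt{s\ln(200t)},\qquad N(u)=\{c\in A(u)\cap C:\ d(u,c)\le2s\}.$$
We cap $X$ using nearby ancestors, and then average its maxima over balls:
\begin{align*}
Y_w&=\min\Big\{X_w,\ B+\min_{c\in N(w)}X_c\Big\},\\
H_u(\sigma)&=\max\{Y_w:\ w\in C,\ \rho(u,w)\le\sigma\},\\
W_u&=\frac1s\int_0^sH_u(\sigma)\,d\sigma.
\end{align*}
A ball may contain far more than $t$ vertices. The cap ensures that its maximum is nevertheless controlled by the ancestors of its center.

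Call $u$ \emph{good} if $|X_c-X_u|\le B$ for all $c\in N(u)$. Each such difference is a centered Gaussian of variance at most $2s$, so
\begin{equation}\label{eq:good}
\Pr[u\mbox{ is not good}]\le2t\,e^{-B^2/(4s)}=\tfrac1{100}.
\end{equation}

\begin{cl}\label{cl:lip}
If $u,v$ are good and $\rho(u,v)\le s$, then $|W_u-W_v|\le2B\rho(u,v)/s$.
\end{cl}
\begin{proof}
Since $u$ is good, $Y_u=X_u$, and so $H_u(0)\ge X_u$. If $\rho(u,w)\le2s$, then Claim~\ref{cl:anc} gives a vertex $c\in N(u)\cap N(w)$, and $Y_w\le B+X_c\le X_u+2B$. Thus $H_u$ takes values in $[X_u,X_u+2B]$ on $[0,2s]$.

Let $p=\rho(u,v)$. We have $H_v(\sigma)\le H_u(\sigma+p)$ for all $\sigma\ge0$, so
$$s(W_v-W_u)\le\int_s^{s+p}H_u(\sigma)\,d\sigma-\int_0^pH_u(\sigma)\,d\sigma\le2Bp.$$
The same holds with $u$ and $v$ exchanged. \qed
\end{proof}

\begin{cl}\label{cl:var}
For every $u\in C$, we have $\mathrm{Var}(W_u-X_u)\le3s$.
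\end{cl}
\begin{proof}
As a function of $\gamma$, the quantity $W_u-X_u$ is formed by minima, maxima and an average from functions $\gamma\mapsto\langle\gamma,z_c-z_u\rangle+\mathrm{const}$. Here $c\in N(w)$ for some $w$ with $\rho(u,w)\le s$; note that $w\in N(w)$. Hence $\|z_c-z_u\|_2^2=d(u,c)\le3s$. So $W_u-X_u$ is a $\sqrt{3s}$-Lipschitz function of $\gamma$. By the Gaussian Poincar\'e inequality, a $K$-Lipschitz function of a standard Gaussian vector has variance at most $K^2$~\cite[\S3.7]{BLM}. \qed
\end{proof}

\paragraph{Proof of Lemma~\ref{lem:gauss}.} Repeat the construction with an independent Gaussian vector to obtain $X'$ and $W'$. Let $U$ be the set of vertices that are good in both copies. Choose $\theta$ uniformly from $[0,2\pi)$, and define
$$Z_u=\frac{W_u-W'_u}{\sqrt r},\qquad\mu=\min\Big\{\frac s2,\ \frac{s\sqrt r}{4B}\Big\},\qquad f_0(u)=\mu\sin(Z_u+\theta).$$
For $u,v\in U$ we have $|f_0(u)-f_0(v)|\le\rho(u,v)$. This follows from Claim~\ref{cl:lip} if $\rho(u,v)\le s$, and from $2\mu\le s$ otherwise. Hence
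$$f(u)=\min\Big\{\mu,\ \min_{w\in U}\big(f_0(w)+\rho(u,w)\big)\Big\}$$
agrees with $f_0$ on $U$, takes values in $[-\mu,\mu]\subseteq[-r,r]$, and is Lipschitz along $\T$. (An empty minimum is $+\infty$.)

Now fix $u,v$ with $r\le d(u,v)\le2r$. Write $Z_u=(X_u-X'_u)/\sqrt r+e_u$. The error $e_u$ is the difference of two independent copies of $(W_u-X_u)/\sqrt r$. By Claim~\ref{cl:var}, $\E e_u^2\le6s/r=0.003$, and so $\Pr[|e_u|>\frac14]\le0.048$. The same holds for $v$.

We have $Z_u-Z_v=\zeta+e_u-e_v$, where $\zeta$ is a centered Gaussian of variance $2d(u,v)/r\in[2,4]$. The absolute value of a standard Gaussian lies in $[1/\sqrt2,\,3/2]$ with probability more than $\frac13$. Therefore $\Pr[1\le|\zeta|\le3]>\frac13$. Together with~\eqref{eq:good}, a union bound gives
$$\Pr\big[u,v\in U\mbox{ and }\tfrac12\le|Z_u-Z_v|\le\tfrac72\big]\;\ge\;\tfrac13-2(0.048)-4(0.01)\;>\;\tfrac16.$$
This event does not depend on $\theta$. When it occurs,
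$$\E_\theta|f(u)-f(v)|=\frac{4\mu}\pi\Big|\sin\frac{Z_u-Z_v}2\Big|\ge\frac{4\mu}\pi\sin\frac14>0.3\,\mu.$$
Thus $\E|f(u)-f(v)|\ge\mu/20$. The lemma holds with $\beta=20r/\mu$, which depends only on $t$ and is $O(\sqrt{\log t})$. \qed

\subsection{Choosing Landmarks}\label{sec:landmark}

\paragraph{Proof of Theorem~\ref{thm:single}.} Sample $f$ by Lemma~\ref{lem:gauss}. For each $c\in C$, independently choose $\eta_c$ uniformly from the interval $\big[(|A(c)|-1)\epsilon,\ |A(c)|\epsilon\big)$. Thus $0\le\eta_c\le t\epsilon$, and deeper vertices get strictly larger shifts. For $u,c\in C$, let $h_c(u)=f(c)+\eta_c+d(u,c)$. Define
$$g(u)=\min_{c\in A(u)\cap C}h_c(u),$$
and let $\ell(u)$ be the minimizer, which is almost surely unique. Then $g(u)-d(u,\ell(u))$ depends only on $\ell(u)$.

\smallskip\noindent\emph{Range and separation.} Since $f$ is Lipschitz along $\T$, we have $g(u)\ge f(u)$. Taking $c=u$ gives $g(u)\le f(u)+t\epsilon$. As $t\epsilon\le r/(2\beta)$, properties 1 and 3 follow from Lemma~\ref{lem:gauss}.

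\smallskip\noindent\emph{The Lipschitz condition.} Let $a,b\in C$, where $a$ is a proper ancestor of $b$, and let $I=A(b)\cap C$. Every $c\in I\setminus A(a)$ is a proper descendant of $a$, so
$$h_c(a)\ge f(a)+\eta_c>f(a)+\eta_a=h_a(a).$$
We may therefore take the minima that define $g(a)$ and $g(b)$ over the same set $I$, without changing the minimizers. Each $h_c$ satisfies $|h_c(a)-h_c(b)|\le d(a,b)$, and hence so does $g$.

\smallskip\noindent\emph{Stability.} Keep $a$, $b$ and $I$ as above. Fix $c\in I$, and condition on $f$ and on all shifts except $\eta_c$. This determines $h^*=\min_{c'\in I\setminus\{c\}}h_{c'}(a)$. If $\ell(a)=c$ and $\ell(b)=c'\ne c$, then
$$h_c(a)\le h^*\le h_{c'}(b)+d(a,b)\le h_c(b)+d(a,b)\le h_c(a)+2d(a,b).$$
This confines $\eta_c$ to a fixed interval of length $2d(a,b)$, which has probability at most $2d(a,b)/\epsilon$. Summing over the at most $t$ choices of $c$ proves property 2. \qed

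\section{Graphs of Arbitrary Treewidth}

It remains to deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:depth} and the known results in \S\ref{sec:prelim}. If $G$ has no edges, then $\Phi^*=0$ and the problem is trivial. So let $k\ge1$, and compute $k'$ and an elimination tree by Theorem~\ref{thm:tree}.

If $(k')^2\le\log n$, then $2^{O(k^2)}=n^{O(1)}$. Theorem~\ref{thm:ckm} gives an $O(1)$-approximation in polynomial time.

Otherwise $\log n<(k')^2$. Let $t=(k'+1)(1+(k')^2)$. This bounds both $\log n$ and the height of the elimination tree, and $t=O(k^6)$. Theorem~\ref{thm:depth} gives the ratio $O(\log^{3/2}t)=O(\log^{3/2}(k+1))$ in polynomial time. \qed

\end{document}
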